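\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\EL{\mathcal{EL}}
\def\FPML{\mathcal{FPML}}
\def\C{\mathcal C}
\def\T{\mathcal T}
\def\RR{\mathcal R}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Mod{\mathrm{Mod}}
\def\thin{\mathrm{thin}}

\title{Connectivity and dimension of the space of ending laminations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We find the exact degree of connectivity of the space of ending laminations of a surface of genus $g$ with $p$ punctures, where $3g+p\geq 5$: its first nonzero homotopy group occurs in degree $3g+p-4$. In genus at most three, with any number of punctures, we prove that the space is homeomorphic to the N\"obeling space of that dimension, as conjectured by Hensel and Przytycki. In higher genus we prove that its dimension is at most $4g+p-7$. The same statements hold for the Gromov boundary of the complex of curves.
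\end{abstract}

\section{Introduction}

Let $\Sigma=\Sigma_{g,p}$ be an orientable surface of genus $g$ with $p$ punctures. Set $\xi=3g-3+p$ and $n=\xi-1$, and assume throughout that $n\geq 1$. We write $\EL=\EL(\Sigma)$ for the space of ending laminations on $\Sigma$. The $n$--dimensional \textbf{N\"obeling space} is the set of points of $\R^{2n+1}$ with at most $n$ rational coordinates.

\begin{theorem}\label{nobeling}
If $g\leq 3$, then $\EL(\Sigma_{g,p})$ is homeomorphic to the $n$--dimensional N\"obeling space.
\end{theorem}

Leininger and Schleimer \cite{LS} proved that $\EL$ is connected when $g\geq 4$, or $g\geq 2$ and $p\geq 1$; see also \cite{LMS}. Gabai proved that $\EL$ is always path connected \cite{G1}, and then that it is $(n-1)$--connected and locally $(n-1)$--connected \cite{G2}. Hensel and Przytycki \cite{HP} proved Theorem \ref{nobeling} for $n=1$ and conjectured that its conclusion holds for all surfaces, a question also raised by Bestvina and Bromberg. Gabai \cite{G2} confirmed this for punctured spheres, and hence for $\Sigma_{2,0}$, which has the same curve complex as $\Sigma_{0,6}$.

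Our second result shows that Gabai's connectivity theorem is optimal in every genus.

\begin{theorem}\label{sharp}
For every $\Sigma$, the group $H_n(\EL;\Z)$ has infinite rank, and every nonempty open subset of $\EL$ contains a singular $n$--sphere which is nonzero in this group. Thus the first nonzero homotopy group of $\EL$ is $\pi_n$, and $\EL$ is not locally $n$--connected at any point.
\end{theorem}

In higher genus, duality with Harer's theorem on the curve complex suggests a different picture. It led Gabai \cite[Section 19]{G2} to propose as a model the set of points of $\R^{2n+1}$ with at most $k$ rational coordinates, for a certain $k>n$. All such spaces are $n$--connected, so Theorem \ref{sharp} rules them out.

Gabai \cite{G2} also proved that $n\leq\dim\EL\leq 4g+p-4$, with upper bound $4g-5$ for closed surfaces. Bestvina and Bromberg \cite{BB} obtained the same upper bounds for capacity dimension. Hamenst\"adt \cite{Ham} proved $\dim\EL\leq\mathrm{vcd}(\Mod(\Sigma))-1$ and expected this to be sharp. In positive genus her bound is $4g+p-5$ when $p>0$, and $4g-6$ when $p=0$. Theorem \ref{nobeling} and the next result show that it is not sharp whenever it exceeds $n$.

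\begin{theorem}\label{dimension}
If $g\geq 3$, then $\dim\EL(\Sigma_{g,p})\leq 4g+p-7$.
\end{theorem}

By Klarreich's theorem \cite{Kl}, $\EL(\Sigma)$ is the Gromov boundary of the complex of curves $\C(\Sigma)$. We therefore have the following.

\begin{corollary}
If $\partial\C(\Sigma)$ and $\partial\C(\Sigma')$ are homotopy equivalent, then $\xi(\Sigma)=\xi(\Sigma')$. If both surfaces have genus at most three and $\xi(\Sigma)=\xi(\Sigma')$, then the boundaries are homeomorphic.
\end{corollary}

The groups without accidental parabolics in the boundary of a Bers slice form a space $\partial_0B_Y$ homeomorphic to $\EL$ \cite[Section 6]{LS}. So the three theorems also describe $\partial_0B_Y$.

We do not prove the Hensel--Przytycki conjecture for $g\geq 4$, where our upper bound on the dimension exceeds $n$ by $g-3$. We do reduce it, for all $p$ at once, to a vanishing statement for the cohomology of the mapping class group of the closed surface (Remark \ref{reduction}).

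\subsection{Plan of the paper}

The basic observation is that no ending lamination is invariant under a reflection of the surface. In Section \ref{twisting} we deduce that the twisting numbers of an ending lamination about a pants decomposition are never all integers. A degree argument then proves Theorem \ref{sharp}.

In Section \ref{modules} we consider modules over the mapping class group which are acyclic for reducible subgroups. We show that cohomology with such coefficients vanishes in degrees where general cohomology does not. For closed surfaces this uses reflections again, together with Broaddus's generator for the homology of the curve complex. To add a puncture we use the trees studied by Kent, Leininger and Schleimer \cite{KLS}.

Section \ref{dimsection} converts this vanishing into a bound on dimension, in the spirit of Bestvina and Mess \cite{BM}. Section \ref{discs} uses the dual vanishing of homology to push discs off to infinity in $\EL$. This verifies the remaining hypothesis in the characterization of N\"obeling spaces.

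\section{Preliminaries}

\subsection{Laminations}

Let $\FPML$ be the space of projective measured laminations supported on ending laminations, and let $\phi:\FPML\to\EL$ be the quotient map. The map $\phi$ is closed and its fibers are compact convex cells \cite[Section 1]{G2}. In particular, preimages of compact sets are compact. By the Vietoris--Begle theorem, $\phi$ induces an isomorphism on \v Cech cohomology, as does its pullback under a map from a compact metric space.

\begin{theorem}[Gabai \cite{G2}]\label{gabai}
The space $\EL$ is a finite dimensional Polish space which is $(n-1)$--connected and locally $(n-1)$--connected.
\end{theorem}

A space $X$ has the \textbf{locally finite $n$--discs property} if, for every open cover $\U$ and every sequence of maps $f_i:I^n\to X$, there are maps $g_i:I^n\to X$ such that
\begin{itemize}
\item for all $i$ and $t$, some member of $\U$ contains both $f_i(t)$ and $g_i(t)$, and
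\item every point has a neighborhood meeting $g_i(I^n)$ for only finitely many $i$.
\end{itemize}
We use the characterization theorem of Ageev, Levin and Nag\'orko \cite{Ag,Le,Na} in the form given in \cite[Section 2]{HP}.

\begin{theorem}\label{characterization}
An $n$--dimensional Polish space which is $(n-1)$--connected, locally $(n-1)$--connected and has the locally finite $n$--discs property is homeomorphic to the $n$--dimensional N\"obeling space.
\end{theorem}

\subsection{Mapping class groups}

We fix a torsion free subgroup $\Gamma<\Mod(\Sigma)$ of finite index. If $g\geq 2$, we take the preimage in the pure mapping class group of the level three subgroup of $\Mod(\Sigma_{g,0})$. Multicurves are always nonempty. Their stabilizers in $\Gamma$ are of type FP.

We need the following results of Harer \cite{Har}. The group $\Gamma$ is a duality group. Its cohomological dimension is $\xi$ if $g\leq 1$, and $4g-5$ if $p=0$. The complex $\C=\C(\Sigma)$, which has dimension $n$, is simply connected if $n\geq 2$ and is $(2g-3)$--connected if $p=0$.

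\subsection{Teichm\"uller space and its thick part}\label{thick}

The extended mapping class group $\Mod^\pm(\Sigma)$ acts properly on Teichm\"uller space $\T$. Fix $\epsilon>0$ so that curves of hyperbolic length at most $\epsilon$ are disjoint. For a multicurve $\mu$, let $\T_\mu$ be the set where all components of $\mu$ have length less than $\epsilon$. Let $\T_\thin$ be the union of these sets.

Any two points of $\T$ are joined by a unique Weil--Petersson geodesic, and length functions are convex along it \cite{Wo}. So each $\T_\mu$ is contractible, and the nerve map $\T_\thin\to\C$ is an equivariant map and a homotopy equivalence. Any map sending each simplex $\mu_0\subset\dots\subset\mu_k$ of the barycentric subdivision of $\C$ into $\T_{\mu_0}$ is a homotopy inverse.

Choose a smooth function $\chi$ on $(0,\infty)$ which tends to infinity at $0$, has negative derivative on $(0,\epsilon)$, and vanishes on $[\epsilon,\infty)$. Set
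\[ b=\sum_\gamma\chi(\ell_\gamma),\qquad E=\{b\leq 1\}\subset\T. \]
Length functions of disjoint curves have independent differentials. A partition of unity therefore gives a $\Mod^\pm(\Sigma)$--invariant vector field on $\T_\thin$ along which every length $\ell_\gamma\leq\epsilon$ increases and $b$ decreases at unit speed. Its flow identifies $\T_\thin$ with $\partial E\times(0,\infty)$, and gives an equivariant deformation retraction of $\T$ to $E$. Along each nonconstant track of this retraction some fixed curve stays shorter than $\epsilon$.

Thus $E$ is a contractible oriented $2\xi$--manifold with $\partial E\simeq\C$, on which $\Gamma$ acts freely and cocompactly. We fix a $\Gamma$--invariant triangulation of $E$ and a vertex $o$.

\subsection{The complex of curves}

Assign to each point of $\T$ a shortest curve, $\Gamma$--equivariantly. Pulling back the distance in the curve graph gives a $\Gamma$--invariant pseudo-metric $d$ on $\T$. It is Gromov hyperbolic \cite{MM}, with boundary $\EL$ \cite{Kl}. Sets which are $d$--bounded are usually not compact.

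Write $|x|=d(o,x)$, and let $(x|y)$ be the Gromov product at $o$ of $x,y\in\T\cup\EL$. We write $O(1)$ for errors bounded in terms of the choices made so far. A \textbf{ray} is a $(1,O(1))$--quasi-geodesic ray. We constantly use the inequality
\[ (x|z)\geq\min\{(x|y),(y|z)\}-O(1). \]

Teichm\"uller geodesics project to uniform unparametrized quasi-geodesics in the curve graph \cite[Theorem 2.3]{MM}. Contract $E$ to $o$ along these geodesics, and then retract to $E$. Every point $y'$ on the resulting track of $y$ satisfies
\begin{equation}\label{track}
(y'|y)\geq|y'|-O(1).
\end{equation}
Let $\Omega(R)$ be the full subcomplex of $E$ spanned by the vertices with $|y|\leq R$. By \eqref{track}, $\Omega(R)$ is null-homotopic in $\Omega(R+O(1))$.

\begin{lemma}\label{approx}
For any function $r:\EL\to[0,\infty)$ there are continuous maps $s:\EL\to[0,\infty)$ and $\rho:\EL\to E$ such that, for every $L'\in\EL$,
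\begin{enumerate}
\item there is $L\in\EL$ with $(L'|L)\geq r(L)$ and $s(L')\geq r(L)$, and
\item $|\rho(L')|=s(L')+O(1)$ and $(\rho(L')|L')\geq s(L')-O(1)$.
\end{enumerate}
The errors do not depend on $r$.
\end{lemma}

\begin{proof}
The interiors of the sets $\{L':(L'|L)\geq r(L)\}$ cover $\EL$. Averaging the numbers $r(L)$ with a subordinate partition of unity gives $s$.

Choose a vertex $y(L')$ within $O(1)$ of the point at distance $s(L')$ along a ray from $o$ to $L'$. There is a locally finite open cover of $\EL$, of order at most $\dim\EL+1$, on each member of which $y$ varies by $O(1)$. Send each vertex of the nerve to a value of $y$ on the corresponding member. Extend over successive skeleta using translates of the null-homotopies of the sets $\Omega(R)$. Composing with a canonical map to the nerve gives $\rho$, with $d(\rho(L'),y(L'))=O(1)$.
\end{proof}

Bowditch \cite{Bow} proved that the action on the curve graph is acylindrical. In particular, given $R$, only finitely many mapping classes move each of two sufficiently distant points by at most $R$.

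\begin{lemma}\label{acyl}
For every $R$ there is $D$ with the following property. If $Z\subset\EL$ is compact and $w\in E\cup\EL$, then only finitely many $h\in\Gamma$ satisfy both $|ho|\leq R$ and $(hL|w)\geq D$ for some $L\in Z$.
\end{lemma}

\begin{proof}
Suppose that distinct elements $h_i$ satisfy these conditions, with points $L_i\in Z$. We may assume that $L_i\to L$, so that $(h_iL_i|h_iL)\to\infty$. After discarding finitely many terms, $(h_iL|h_1L)\geq D-O(1)$. The elements $k_i=h_1^{-1}h_i$ then satisfy $|k_io|\leq 2R$ and $(k_iL|L)\geq D-R-O(1)$.

Let $y$ be the point at distance $D/2$ along a ray from $o$ to $L$. If $D$ is large compared to $R$, then $d(k_iy,y)\leq 2R+O(1)$ for all $i$. For large $D$ this contradicts acylindricity.
\end{proof}

\section{Reflections and twisting}\label{twisting}

A \textbf{reflection} is an orientation reversing isometric involution of a hyperbolic structure on $\Sigma$ which has a fixed point. Its fixed set is a union of closed geodesics and geodesics joining cusps. The next lemma is an elementary relative of the theorem of Danthony and Nogueira \cite{DN} that typical foliations of nonorientable surfaces have closed leaves.

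\begin{lemma}\label{mirror}
No ending lamination is invariant under a reflection.
\end{lemma}

\begin{proof}
Suppose that the reflection $\sigma$ preserves $L\in\EL$. Since $L$ fills, some leaf $\ell$ crosses the fixed set of $\sigma$ transversely. The leaves $\ell$ and $\sigma\ell$ meet, so they are equal. Every half-leaf is dense in $L$, so $\ell$ crosses the fixed set a second time. As $\ell$ is not closed, $\sigma$ acts on it as an isometry of the real line with two fixed points. So $\sigma$ fixes $\ell$ pointwise, contradicting transversality.
\end{proof}

Fix a pants decomposition $\alpha_1,\dots,\alpha_\xi$, with Dehn twists $T_1,\dots,T_\xi$. For $k\in\Z^\xi$ write $T^k=T_1^{k_1}\cdots T_\xi^{k_\xi}$.

\begin{proposition}\label{tau}
There is a continuous map $\tau:\FPML\to\R^\xi-\Z^\xi$ with $\tau(T^k\lambda)=\tau(\lambda)+k$ for all $k\in\Z^\xi$.
\end{proposition}

\begin{proof}
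Glue hyperbolic pairs of pants along the $\alpha_i$ so that their seams match. Reflecting in the seams defines a reflection $\sigma$ preserving each $\alpha_i$. Hence $\sigma T_i=T_i^{-1}\sigma$.

Let $(m_i,t_i)$ be Dehn--Thurston coordinates \cite{PH}, where $m_i$ is the intersection number with $\alpha_i$. On the set where all $m_i>0$, which contains the filling laminations, these coordinates are continuous and homogeneous and determine the measured lamination. The twist $T_i$ adds $m_i$ to $t_i$ and fixes the other coordinates. Define
\[ \tau_i(\lambda)=\frac{t_i(\lambda)-t_i(\sigma\lambda)}{2m_i(\lambda)}. \]
This is scale invariant, and $\tau(T^k\lambda)=\tau(\lambda)+k$. If $\tau(\lambda)=0$, then $\lambda$ and $\sigma\lambda$ have the same coordinates, which Lemma \ref{mirror} forbids. By equivariance $\tau$ omits all of $\Z^\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
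For $k\in\Z^\xi$, let $\omega_k\in\check H^n(\EL)$ be the class for which $\phi^*\omega_k$ is the pullback by $\tau$ of the generator of $H^n(\R^\xi-\{k\})$.

Let $\Lambda$ be the $n$--skeleton of the standard cubulation of $\R^\xi$. Since $\EL$ is $(n-1)$--connected, there is a $\Z^\xi$--equivariant map $G:\Lambda\to\EL$. The group $\Z^\xi$ acts cocompactly on
\[ Y=\{(u,\lambda)\in\Lambda\times\FPML \mid G(u)=\phi(\lambda)\}. \]
So there is an integer $N$ with $\|\tau(\lambda)-u\|_\infty<N$ on $Y$.

For $a\in 2N\Z^\xi$, let $S_a\subset\Lambda$ be the boundary of the cube of radius $N$ about $a$, and let $Y_a\subset Y$ be its preimage. The projection $Y_a\to S_a$ induces an isomorphism on \v Cech cohomology. For $k\in 2N\Z^\xi$, the straight line homotopy from this projection to $\tau$ avoids $k$. Hence $\omega_k$ evaluates on $G_*[S_a]$ to $1$ if $k=a$, and to $0$ otherwise. The classes $G_*[S_a]$ are therefore independent in $H_n(\EL;\Z)$.

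Let $U\subset\EL$ be open and nonempty. The compact set $G(S_0)$ is not all of $\EL$, because $\tau$ is unbounded. Pairs of fixed points of pseudo-Anosov mapping classes are dense in $\EL\times\EL$. So we may choose one with attracting point in $U$ and repelling point outside $G(S_0)$. A large power of it carries $G(S_0)$ into $U$.
\end{proof}

\section{Acyclic modules}\label{modules}

Let $\RR$ be the collection of subgroups of $\Gamma$ which are of type FP and preserve a multicurve. It includes the trivial subgroup. A $\Gamma$--module $V$ is \textbf{$\RR$--acyclic} if $H^i(H;V)=0$ for all $H\in\RR$ and all $i>0$. Set
\[ c=\begin{cases}3g+p-3 & \text{if } g\leq 3,\\ 4g+p-6 & \text{if } g\geq 3.\end{cases} \]
The formulas agree when $g=3$.

\begin{theorem}\label{vanishing}
If $V$ is $\RR$--acyclic, then $H^i(\Gamma;V)=0$ for all $i>c$.
\end{theorem}

\subsection{Closed surfaces}

In this subsection $p=0$ and $g\geq 3$. We begin with Broaddus's description of the homology of $\C$; see \cite[Section 4]{Bro} and also \cite[Section 4]{BBM}.

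\begin{theorem}[Broaddus]\label{broaddus}
There are simple loops $x_1,\dots,x_{2g}$ in $\Sigma$, meeting only at a common basepoint, where $x_i$ and $x_j$ cross exactly when $|i-j|=1$, with the following property. For a nonempty proper subset $I\subset\{1,\dots,2g\}$, let $X_I$ be a regular neighborhood of $\bigcup_{i\in I}x_i$. Define $W:\partial\Delta^{2g-1}\to\C$ by sending the barycenter of the face $I$ to the barycenter of the multicurve $\partial X_I$, and extending linearly. Then the $\Mod(\Sigma)$--translates of $W$ generate $H_{2g-2}(\C;\Z)$.
\end{theorem}

\begin{lemma}\label{realsphere}
The sphere $W$ is homotopic into the fixed set $\C^\sigma$ of a reflection $\sigma$.
\end{lemma}

\begin{proof}
Perturb the $x_i$ near the basepoint to obtain a chain of curves $c_1,\dots,c_{2g}$, in which consecutive curves meet once and the others are disjoint. Let $Y_I\subset X_I$ be a regular neighborhood of $\bigcup_{i\in I}c_i$. Define $W'$ in the same way as $W$, using $Y_I$. Both maps send the face $I$ into the subcomplex spanned by the curves contained in $X_I$. These subcomplexes are cones and increase with $I$, so $W$ and $W'$ are homotopic.

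All chains of length $2g$ are equivalent under homeomorphisms. We may thus take $\Sigma$ to be the Riemann surface $y^2=(x-1)(x-2)\cdots(x-2g-2)$, with $c_i$ the preimage of the interval $[i,i+1]$. Complex conjugation is a reflection preserving every $c_i$. It preserves every $\partial Y_I$, and so fixes the image of $W'$.
\end{proof}

\begin{proposition}\label{closed}
If $p=0$, $g\geq 3$ and $V$ is $\RR$--acyclic, then $H^{4g-5}(\Gamma;V)=0$.
\end{proposition}

\begin{proof}
The homology of $(E,\partial E)$ vanishes below degree $2g-1$, and in that degree it is $H_{2g-2}(\C)$. Poincar\'e--Lefschetz duality gives
\[ H^{4g-5}(\Gamma;V)\cong H_{2g-1}(E/\Gamma,\partial E/\Gamma;V)\cong H_{2g-1}(E,\partial E)\otimes_\Gamma V. \]
It suffices to show that $w\otimes v=0$ whenever $v\in V$ and $w$ is the class of a translate of $W$. By Lemma \ref{realsphere}, this translate is homotopic into $\C^\sigma$ for some reflection $\sigma$.

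The reflection acts on $\T$ as an antiholomorphic isometric involution. Its fixed set $\T^\sigma$ is therefore a Weil--Petersson convex submanifold of real dimension $\xi$. The flow of Section \ref{thick} preserves $\T^\sigma$. So $E^\sigma=E\cap\T^\sigma$ is a contractible $\xi$--manifold, whose boundary is a deformation retract of $\T_\thin\cap\T^\sigma$.

The set $\C^\sigma$ is the subcomplex of the barycentric subdivision spanned by the $\sigma$--invariant multicurves. For such a multicurve $\mu$, the set $\T_\mu\cap\T^\sigma$ is convex. It is nonempty, since it contains the midpoint of $x$ and $\sigma x$ for any $x\in\T_\mu$. So the homotopy equivalence $\C\to\T_\thin$ can be chosen to send $\C^\sigma$ into $\T^\sigma$. It follows that $w$ is the image of a class $w_\sigma\in H_{2g-1}(E^\sigma,\partial E^\sigma)$.

Let $H$ be the group of elements of $\Gamma$ which commute with $\sigma$ and preserve the orientation of $E^\sigma$. Only finitely many conjugates of $\sigma$ have a fixed point in a given compact subset of $E$. Hence $H$ acts cocompactly on $E^\sigma$, and is of type FP. It preserves the isotopy class of the multicurve fixed pointwise by $\sigma$, so $H\in\RR$. Now $w\otimes v$ is the image of the class of $w_\sigma\otimes v$ in
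\[ H_{2g-1}(E^\sigma/H,\partial E^\sigma/H;V)\cong H^{\xi-2g+1}(H;V)=H^{g-2}(H;V). \]
This group vanishes because $g\geq 3$.
\end{proof}

\subsection{Adding punctures}

Let $g\geq 2$, and let $\Sigma'$ be obtained from $\Sigma$ by adding a puncture $z$. Write $\Gamma'$ and $\RR'$ for the corresponding objects. With $\pi=\pi_1(\Sigma,z)$, we have the Birman exact sequence
\[ 1\to\pi\to\Gamma'\to\Gamma\to 1. \]

\begin{proposition}\label{birman}
Let $k\geq 1$, and suppose that $H^i(\Gamma;V)=0$ for all $i>k$ and all $\RR$--acyclic $V$. Then $H^i(\Gamma';V')=0$ for all $i>k+1$ and all $\RR'$--acyclic $V'$.
\end{proposition}

\begin{proof}
Let $H\in\RR$ preserve the multicurve $\mu$, and let $H'<\Gamma'$ be its preimage. Viewed as the group of lifts of $H$ to the universal cover of $\Sigma$, the group $H'$ acts on the tree dual to the preimage of $\mu$; see \cite{KLS}. The stabilizer of a vertex preserves the multicurve in $\Sigma'$ obtained by placing $z$ in the corresponding complementary region. The stabilizer of an edge preserves the multicurve obtained by placing $z$ between two parallel copies of the corresponding curve.

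Each stabilizer has a finitely generated free normal subgroup, with quotient of finite index in $H$. So all stabilizers belong to $\RR'$. Subdividing the tree to avoid inversions, the Mayer--Vietoris sequence gives
\begin{equation}\label{tree}
H^i(H';V')=0\qquad\text{for } i\geq 2.
\end{equation}

Let $I^*$ be an injective resolution of $V'$ over $\Gamma'$, and let $J^*=(I^*)^\pi$. This is a complex of injective $\Gamma$--modules. By \eqref{tree} with $H$ trivial, it is exact in degrees at least $2$. Thus $J^1\to J^2\to\cdots$ is an injective resolution of $V=\ker(J^1\to J^2)$. For every subgroup $H<\Gamma$, with preimage $H'$, we obtain
\[ H^i(H;V)\cong H^{i+1}(H';V')\qquad\text{for } i\geq 1. \]
By \eqref{tree}, $V$ is $\RR$--acyclic. Taking $H=\Gamma$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
If $g\leq 1$ or $(g,p)=(2,0)$, then $c$ is the cohomological dimension of $\Gamma$. If $g\geq 3$ and $p=0$, the cohomological dimension is $4g-5=c+1$, and we apply Proposition \ref{closed}. The remaining cases follow from Proposition \ref{birman} by induction on $p$.
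\end{proof}

\subsection{Bounded supports}

Let $A$ be an abelian group and $(Y_a)$ a family of subsets of $E$. Let $V$ be the group of families of functions $f_a:\Gamma\to A$ for which there is $R$, independent of $a$, with
\[ f_a(h)\neq 0\quad\Longrightarrow\quad d(ho,Y_a)\leq R. \]
The group $\Gamma$ acts on $V$ by $(kf)_a(h)=f_a(hk)$. A simplicial chain or cochain of $E/\Gamma$ with coefficients in $V$ is the same as a family of possibly infinite chains or cochains of $E$, with coefficients in $A$, supported within a uniform $d$--distance of the sets $Y_a$.

\begin{lemma}\label{acyclic}
The module $V$ is $\RR$--acyclic.
\end{lemma}

\begin{proof}
Let $H\in\RR$. Define $V_R$ by requiring each $f_a$ to be supported on the cosets $hH$ which contain an element $h'$ with $d(h'o,Y_a)\leq R$. The orbit $Ho$ is $d$--bounded, so $V$ is the increasing union of the $H$--modules $V_R$. Each $V_R$ is a product of copies of the coinduced module $A^H$, and so has no higher cohomology. Since $H$ is of type FP, its cohomology commutes with increasing unions.
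\end{proof}

\begin{corollary}\label{propagation}
There is $R_0$ such that every integral simplicial cocycle $z$ on $E$ of degree greater than $c$ is the coboundary of a cochain supported within $d$--distance $R_0$ of the support of $z$.
\end{corollary}

\begin{proof}
Only finitely many degrees occur. In a given degree, index the family $(Y_z)$ by all cocycles $z$, and let $Y_z$ be the support of $z$. The tautological family $(z)$ is a cocycle with coefficients in $V$. It is a coboundary by Theorem \ref{vanishing} and Lemma \ref{acyclic}.
\end{proof}

\section{Dimension}\label{dimsection}

A subset of $E$ \textbf{accumulates} at $L\in\EL$ if $(y|L)$ is unbounded on it. It is \textbf{sparse} if it accumulates nowhere. These properties are unchanged on passing to a bounded $d$--neighborhood.

\begin{proposition}\label{cech}
For every closed set $A\subset\EL$ and every $q\geq c$, we have $\check H^q(\EL,A;\Z)=0$.
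\end{proposition}

\begin{proof}
Represent a class by a cocycle $u$ on the nerve $N$ of a locally finite open cover $\U$. It vanishes on the subcomplex $N_A$ of simplices whose vertices have a common point in $A$. We transfer $u$ to $E$, correct it to a cocycle, and transfer it back.

\medskip\noindent\emph{Step 1: transfer to $E$.}
Choose an open star refinement $\V$ of $\U$. For $L\in\EL$, choose $U(L)\in\U$ containing all members of $\V$ that contain $L$. For each vertex $y$ of $E$, choose $L(y)\in\EL$ with $(y|L(y))\geq|y|-O(1)$. This is possible: fix distinct $L_1,L_2\in\EL$, choose $h$ with $d(ho,y)=O(1)$, and take one of $hL_1,hL_2$.

Let $B\subset E$ be the subcomplex of simplices for which the points $L(y)$, over all vertices $y$, lie in one member of $\V$. Then $\beta(y)=U(L(y))$ defines a simplicial map $\beta:B\to N$.

For each $L$, choose $W_L\in\V$ containing $L$, and a large number $r(L)$. Call a simplex \emph{close to $L$} if it contains a point $x$ with $(x|L)\geq r(L)$. We take $r(L)$ so large that $W_L$ contains every $L'$ with $(L'|L)\geq r(L)$, and contains $L(y)$ for every vertex $y$ of a simplex close to $L$. Such a simplex lies in $B$, and each vertex of its image under $\beta$ contains $W_L$.

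Let $u_1$ be $\beta^*u$, extended by zero. By the previous paragraph, the support of $\delta u_1$ is sparse, and the support of $u_1$ accumulates at no point of $A$.

\medskip\noindent\emph{Step 2: correction.}
Let $Q(t)$ be the full subcomplex spanned by the vertices $y$ such that $(y|L)\geq|y|-t$ for some $L\in A$. Since $A$ is closed, $Q(t)$ accumulates only at points of $A$. The $R$--neighborhood of $Q(t)$ lies in $Q(t+2R+O(1))$. By \eqref{track}, $Q(t)$ is null-homotopic in $Q(t+O(1))$.

Choose $t_0$ so that $Q(t_0)$ contains $\rho(A)$ for every map $\rho$ given by Lemma \ref{approx}. Choose $t_1>t_0$ so that $Q(t_0)$ is null-homotopic in $Q(t_1)$. Finally choose $t_2$ so that every simplex not in $Q(t_2)$ has distance more than $R_0$ from $Q(t_1)$.

Obtain $u_2$ from $u_1$ by setting it equal to zero on $Q(t_2)$. This changes $u_1$ on a sparse set. So $\delta u_2$ has sparse support and vanishes on $Q(t_2)$. Its degree is $q+1>c$. By Corollary \ref{propagation}, $\delta u_2=\delta w$, where $w$ has sparse support and vanishes on $Q(t_1)$.

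Thus $u_3=u_2-w$ is a cocycle on $(E,Q(t_1))$ which agrees with $\beta^*u$ outside a sparse set. As $E$ is contractible and $q\geq 2$, the map
\[ H^q(E,Q(t_1))\to H^q(E,Q(t_0)) \]
is the restriction $H^{q-1}(Q(t_1))\to H^{q-1}(Q(t_0))$, which is zero. So $u_3$ is trivial in $H^q(E,Q(t_0))$.

\medskip\noindent\emph{Step 3: transfer back.}
Increase each $r(L)$ so that $u_3=\beta^*u$ on all faces of simplices close to $L$. Apply Lemma \ref{approx} to the function $r+O(1)$. For each $L'$ there is then $L$ such that $L'\in W_L$ and the simplex carrying $\rho(L')$ is close to $L$. So every vertex of the image of this simplex under $\beta$ contains $L'$. This says that
\[ \beta\rho:(\EL,A)\to(N,N_A) \]
is a canonical map for $\U$. The original class is therefore $\rho^*\beta^*[u]=\rho^*[u_3]=0$.
\end{proof}

\begin{corollary}\label{dimbound}
We have $n\leq\dim\EL\leq c-1$.
\end{corollary}

\begin{proof}
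For a finite dimensional metric space, covering dimension equals integral cohomological dimension, by Alexandroff's theorem; see \cite[Appendix]{Nag}. The upper bound now follows from Theorem \ref{gabai} and Proposition \ref{cech}. The lower bound holds because the classes $\omega_k$ of Section \ref{twisting} are nonzero.
\end{proof}

This proves Theorem \ref{dimension}, and shows that $\dim\EL=n$ when $g\leq 3$.

\section{Discs in $\EL(\Sigma)$}\label{discs}

Throughout this section $g\leq 3$, so that $c=\xi$.

\begin{lemma}\label{homology}
If $V$ is $\RR$--acyclic, then $H_i(\Gamma;V)=0$ for all $i\leq n$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts on the $n$--dimensional complex $\C$ with simplex stabilizers in $\RR$. The equivariant cohomology spectral sequence shows that
\[ H^k(\partial E/\Gamma;V)\cong H^k_\Gamma(\C;V)=0\qquad\text{for } k>n. \]
The closed manifold $\partial E/\Gamma$ has dimension $2n+1$, so Poincar\'e duality gives $H_i(\partial E/\Gamma;V)=0$ for $i\leq n$. In the same range
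\[ H_i(E/\Gamma,\partial E/\Gamma;V)\cong H^{2\xi-i}(\Gamma;V)=0 \]
by Theorem \ref{vanishing}. Apply the exact sequence of the pair.
\end{proof}

\subsection{Connectivity at infinity}

For a finite set $K$ of vertices, let $\Omega(R,K)$ be the full subcomplex spanned by the vertices of $\Omega(R)$ outside $K$. We say that $\pi_i$ \textbf{vanishes at infinity} if for every $R$ there is $R'$ with this property: for every $K$ there is $K'$ such that every map $S^i\to\Omega(R,K')$ is null-homotopic in $\Omega(R',K)$. We make the same definition for reduced homology. It is important that $R'$ does not depend on $K$.

The next proof uses products of modules as in Brown's finiteness criterion \cite{Brown}.

\begin{lemma}\label{homologyinfinity}
For $0\leq i<n$, reduced homology in degree $i$ vanishes at infinity.
\end{lemma}

\begin{proof}
Suppose that this fails for some $R$. Then there are finite sets $K(R')$, and a sequence of reduced $i$--cycles $z_k$ in $\Omega(R)$ leaving every compact set, with the following property. For each integer $R'>R$, infinitely many $z_k$ fail to bound in $\Omega(R',K(R'))$.

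Write $z_k=\partial a_k$, with $a_k$ a finite chain in $\Omega(R+O(1))$. Let $A$ be the group of integer sequences modulo those which are eventually zero. The sequence $(a_k)$ defines an infinite chain with coefficients in $A$ and $d$--bounded support. It is a cycle, because each simplex occurs in only finitely many $z_k$. By Lemmas \ref{acyclic} and \ref{homology}, it is the boundary of a chain of the same kind.

Choose a representative sequence for each coefficient of this chain. In the $k$--th term keep only the first $k$ simplices, in some fixed enumeration. This gives finite chains $b_k$ such that the chains $a_k-\partial b_k$ lie in a fixed $\Omega(R')$ and leave every compact set. They have boundary $z_k$, and for large $k$ they lie in $\Omega(R',K(R'))$. This is a contradiction.
\end{proof}

\begin{lemma}\label{loops}
If $n\geq 2$, then $\pi_1$ vanishes at infinity.
\end{lemma}

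\begin{proof}
The stabilizer in $\Gamma$ of an edge of $\C$ has a normal subgroup $\Z^2$ of twists, and so has one end. The stabilizer of a vertex $\alpha$ has a normal subgroup $\Z$. Up to finite groups, the quotient is the mapping class group of $\Sigma-\alpha$, which has one end since its complexity is at least two. By Jackson's theorem \cite{Ja}, an extension of a finitely presented one-ended group by $\Z$ has one end and is simply connected at infinity.

For a multicurve $\mu$, let $P_\mu(\ell)\subset E$ be the set where all components of $\mu$ have length at most $\ell$. As $\ell$ grows, these sets exhaust $E$, and the stabilizer of $\mu$ acts cocompactly on each. For fixed $\ell$ they have uniformly bounded $d$--diameter, and a compact set meets only finitely many of them.

Since $\C$ is simply connected, after an equivariant subdivision there is an equivariant simplicial map $\psi:E^{(2)}\to\C$. Choose $\ell_0$ so that $e\subset P_{\psi(e)}(\ell_0)$ for every simplex $e$. By the first paragraph there are $\ell_2>\ell_1>\ell_0$ such that, for every compact $K\subset E$, there are compact sets $K_0\supset K_1\supset K$ with these properties.
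\begin{enumerate}
\item If $\mu$ is a vertex or an edge, any two points of $P_\mu(\ell_0)-K_0$ are joined in $P_\mu(\ell_1)-K_1$.
\item If $\mu$ is a vertex, any loop in $P_\mu(\ell_1)-K_1$ is null-homotopic in $P_\mu(\ell_2)-K$.
\end{enumerate}
The constants work for all $\mu$ because there are finitely many orbits of multicurves. The compact sets work for all $\mu$ because at each stage only finitely many $P_\mu$ meet the set to be avoided.

An edge loop in $\Omega(R)-K_0$ bounds a simplicial disc $f:\Delta\to E^{(2)}$ in $\Omega(R+O(1))$. For a simplex $e$ of $\Delta$, write $\mu(e)=\psi(f(e))$. We redefine $f$ on the dual cell structure, keeping its boundary values.

Send the center of each triangle $e$ to a point of $P_{\mu(e)}(\ell_0)-K_0$. Such a point exists since the stabilizer of $\mu(e)$ is infinite. Extend over the arc dual to each edge $e$ using (1), with $\mu=\mu(e)$. The boundary of the cell dual to a vertex $v$ is now mapped into $P_{\mu(v)}(\ell_1)-K_1$, and we fill it using (2). The new disc avoids $K$, and lies within $d$--distance $O(1)$ of the old one.
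\end{proof}

\begin{proposition}\label{homotopyinfinity}
For $0\leq i<n$, $\pi_i$ vanishes at infinity.
\end{proposition}

\begin{proof}
The cases $i=0,1$ are Lemmas \ref{homologyinfinity} and \ref{loops}. For $i\geq 2$ we use induction and the argument for Ferry's eventual Hurewicz theorem \cite{Fe}.

Choose radii $R=R_0<\dots<R_{i+1}$ in increasing order. Then, given $K=K_{i+1}$, choose $K_i,\dots,K_0$ in that order. Writing $\Omega_j=\Omega(R_j,K_j)$, we can arrange that $\Omega_0\to\Omega_1$ kills $H_i$, and that $\Omega_{j+1}\to\Omega_{j+2}$ kills $\pi_j$ for $0\leq j<i$.

A map $S^i\to\Omega_0$ is null-homologous in a finite subcomplex $B\subset\Omega_1$. Working one skeleton at a time, we extend the inclusion $B\to\Omega_{i+1}$ over the union of $B$ and the cone on $B^{(i-1)}$. This union is $(i-1)$--connected, so the sphere is null-homotopic in it by the Hurewicz theorem.
\end{proof}

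Fix a finite subcomplex $E_0\subset E^{(n)}$ whose translates cover $E^{(n)}$.

\begin{proposition}\label{pushing}
There is $D$ such that, for every finite set $\mathcal W\subset E\cup\EL$, there is a $\Gamma$--equivariant map $G:E^{(n)}\to\EL$ with
\[ (G(x)|w)\leq D\qquad\text{for all } x\in E_0 \text{ and } w\in\mathcal W. \]
\end{proposition}

\begin{proof}
We first claim that there is $R$ such that, for every $K$, there is an equivariant cellular map $\Psi_K:E^{(n)}\to E^{(n)}$ with $\Psi_K(E_0)\subset\Omega(R,K)$.

We construct these maps by induction on skeleta. On vertices we use a large power of a Dehn twist to leave any given finite set while staying $d$--bounded. For the inductive step, choose orbit representatives of the $i$--simplices in $E_0$. Fill the images of their boundaries using Proposition \ref{homotopyinfinity}, and extend equivariantly. The other $i$--simplices of $E_0$ are translates of the representatives by a fixed finite set of group elements. Accounting for them only increases $R$ by $O(1)$ and enlarges the finite set to be avoided. This proves the claim.

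Since $\EL$ is $(n-1)$--connected, there is an equivariant map $F:E^{(n)}\to\EL$. Let $Z=F(E_0)$ and $G=F\Psi_K$. Then $G(E_0)$ is covered by sets $hZ$ with $|ho|\leq R+O(1)$. Taking $K$ large excludes any prescribed finite set of elements $h$. Now apply Lemma \ref{acyl} to each $w\in\mathcal W$.
\end{proof}

\subsection{The main theorem for $g\leq 3$}

\begin{proposition}\label{lfd}
The space $\EL$ has the locally finite $n$--discs property.
\end{proposition}

\begin{proof}
Let an open cover $\U$ and maps $f_i:I^n\to\EL$ be given. Take $D$ from Proposition \ref{pushing}. Let $D'=D+O(1)$ be large enough to absorb the errors below. For each $L$, choose $r(L)$ so that
\[ \{L' \mid (L'|L)\geq r(L)-D'\} \]
lies in a member of $\U$. Let $s$ and $\rho$ be given by Lemma \ref{approx}.

By cellular approximation there are maps $\hat f_i:I^n\to E^{(n)}$ within $d$--distance $O(1)$ of $\rho f_i$. Let $\mathcal F_i$ be the finite set of $h\in\Gamma$ for which $hE_0$ meets $\hat f_i(I^n)$.

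The set $\rho(\EL)$ is sparse. Indeed, if $(\rho(L_k)|L)\to\infty$, then $s(L_k)\to\infty$ and $L_k\to L$, contradicting continuity of $s$. So for each $L$ the number
\[ m(L)=\sup\Big\{(ho|L)\ \Big|\ h\in\bigcup_i\mathcal F_i\Big\} \]
is finite. Let $U_L$ be the interior of $\{L'\mid(L'|L)>m(L)+D'\}$. This is a neighborhood of $L$, so countably many of these sets $U_{L_1},U_{L_2},\dots$ cover $\EL$.

Apply Proposition \ref{pushing} to the finite set
\[ \{h^{-1}o,\ h^{-1}L_1,\dots,h^{-1}L_i \mid h\in\mathcal F_i\} \]
to obtain $G_i$, and define $g_i=G_i\hat f_i$. Suppose that $\hat f_i(t)\in hE_0$. By equivariance, the Gromov product \emph{based at $ho$} of $g_i(t)$ with each of $o,L_1,\dots,L_i$ is at most $D$.

The bound for $o$ gives $(g_i(t)|ho)\geq|ho|-D-O(1)$. As $ho$ is within $O(1)$ of $\rho(f_i(t))$, Lemma \ref{approx}(2) yields
\[ (g_i(t)|f_i(t))\geq s(f_i(t))-D-O(1). \]
By Lemma \ref{approx}(1) and the choice of $r$, the points $f_i(t)$ and $g_i(t)$ lie in a common member of $\U$.

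For the other bounds we use the general inequality $(x|y)\leq(x|y)_z+(z|y)+O(1)$, where $(x|y)_z$ is the product based at $z$. Taking $z=ho$ gives
\[ (g_i(t)|L_a)\leq D+m(L_a)+O(1)\qquad\text{for } a\leq i. \]
So $g_i(I^n)$ misses $U_{L_a}$ whenever $i\geq a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nobeling}]
By Theorem \ref{gabai}, $\EL$ is Polish, $(n-1)$--connected and locally $(n-1)$--connected. It has dimension $n$ by Corollary \ref{dimbound}, and the locally finite $n$--discs property by Proposition \ref{lfd}. Theorem \ref{characterization} applies.
\end{proof}

\begin{remark}\label{reduction}
Sections \ref{dimsection} and \ref{discs} use the genus only through Theorem \ref{vanishing}. Suppose that, for the closed surface of some genus $g\geq 4$, one has $H^i(\Gamma;V)=0$ for all $i>3g-3$ and all $\RR$--acyclic $V$. By Proposition \ref{birman}, the same arguments then show that $\EL(\Sigma_{g,p})$ is the $n$--dimensional N\"obeling space for every $p$. We have proved this vanishing only for $i>4g-6$.
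\end{remark}

\begin{thebibliography}{99}

\bibitem{Ag} S.~M. Ageev, \emph{Axiomatic method of partitions in the theory of N\"obeling spaces, I--III}, Sb. Math. 198 (2007).

\bibitem{BB} M.~Bestvina and K.~Bromberg, \emph{On the asymptotic dimension of the curve complex}, Geom. Topol. 23 (2019).

\bibitem{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem{BBM} J.~Birman, N.~Broaddus and W.~Menasco, \emph{Finite rigid sets and homologically nontrivial spheres in the curve complex of a surface}, J. Topol. Anal. 7 (2015).

\bibitem{Bow} B.~Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).

\bibitem{Bro} N.~Broaddus, \emph{Homology of the curve complex and the Steinberg module of the mapping class group}, Duke Math. J. 161 (2012).

\bibitem{Brown} K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987).

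\bibitem{DN} C.~Danthony and A.~Nogueira, \emph{Measured foliations on nonorientable surfaces}, Ann. Sci. \'Ecole Norm. Sup. 23 (1990).

\bibitem{Fe} S.~Ferry, \emph{A stable converse to the Vietoris--Smale theorem with applications to shape theory}, Trans. Amer. Math. Soc. 261 (1980).

\bibitem{G1} D.~Gabai, \emph{Almost filling laminations and the connectivity of ending lamination space}, Geom. Topol. 13 (2009).

\bibitem{G2} D.~Gabai, \emph{On the topology of ending lamination space}, Geom. Topol. 18 (2014).

\bibitem{Ham} U.~Hamenst\"adt, \emph{An EZ-structure for the mapping class group}, arXiv:2505.18808.

\bibitem{Har} J.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem{HP} S.~Hensel and P.~Przytycki, \emph{The ending lamination space of the five-punctured sphere is the N\"obeling curve}, J. London Math. Soc. 84 (2011).

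\bibitem{Ja} B.~Jackson, \emph{End invariants of group extensions}, Topology 21 (1982).

\bibitem{KLS} A.~E. Kent, C.~J. Leininger and S.~Schleimer, \emph{Trees and mapping class groups}, J. Reine Angew. Math. 637 (2009).

\bibitem{Kl} E.~Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022).

\bibitem{LMS} C.~J. Leininger, M.~Mj and S.~Schleimer, \emph{The universal Cannon--Thurston map and the boundary of the curve complex}, Comment. Math. Helv. 86 (2011).

\bibitem{LS} C.~J. Leininger and S.~Schleimer, \emph{Connectivity of the space of ending laminations}, Duke Math. J. 150 (2009).

\bibitem{Le} M.~Levin, \emph{Characterizing N\"obeling spaces}, arXiv:math/0602361.

\bibitem{MM} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem{Nag} K.~Nagami, \emph{Dimension theory}, with an appendix by Y.~Kodama, Academic Press, 1970.

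\bibitem{Na} A.~Nag\'orko, \emph{Characterization and topological rigidity of N\"obeling manifolds}, Mem. Amer. Math. Soc. 223 (2013).

\bibitem{PH} R.~C. Penner and J.~L. Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Studies 125, 1992.

\bibitem{Wo} S.~Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987).

\end{thebibliography}

\end{document}
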